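\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{enumitem}
\setlist[enumerate,1]{label={\rm(\roman*)}}
\numberwithin{equation}{section}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem*{question}{Question}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
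\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\dra}{\dashrightarrow}
\DeclareMathOperator{\autocorr}{autocorr}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}

\title{Self-correspondences of hypersurfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lazarsfeld and Martin proved that a very general hypersurface of dimension $n$ and degree $d\ge 2n+2$ has auto-correspondence degree $(d-2)^2$. We prove this in the whole general type range $d\ge n+3$, apart from finitely many pairs $(n,d)$, and we describe the minimal correspondences. We also show that a self-correspondence having degree $O(d)$ over one factor is cut out, up to a small residual cycle, by a family of curves of bounded degree.
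\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Continuing their study \cite{LM1} of correspondences between varieties, Lazarsfeld and Martin introduced in \cite{LM2} an invariant that measures how far a variety is from having a non-trivial birational automorphism. They computed it for very general hypersurfaces whose degree is more than twice the dimension. The purpose of this paper is to carry the computation down to the boundary of the general type range.

Let $X$ be a smooth projective variety of dimension $n$. A \emph{self-correspondence} of $X$ is an irreducible $n$-fold $Z\subseteq X\times X$ whose two projections
\[
\xymatrix@R=14pt{ & Z\ar[dl]_a\ar[dr]^b & \\ X & & X}
\]
are dominant. The \emph{auto-correspondence degree} $\autocorr(X)$ is the least value of $\deg(a)\cdot\deg(b)$ over all $Z$ other than the diagonal $\Delta$. Removing $\Delta$ from the fiber square of a rational covering $X\dra\PP^n$ shows that
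\[
\autocorr(X)\ \le\ (\irr(X)-1)^2,
\]
where $\irr(X)$ is the least degree of such a covering. According to \cite[Theorem B]{LM2}, both sides equal $(d-2)^2$ when $X\subseteq \PP^{n+1}$ is a very general hypersurface of degree $d\ge 2n+2$, and the minimum is attained only by projections from points of $X$.

We prove the following.

\begin{theoremalpha}\label{A}
There is an absolute constant $d_0$ with the following property. Let $X\subseteq\PP^{n+1}$ be a very general hypersurface of dimension $n\ge3$ and degree $d\ge\max\{n+3,d_0\}$. Then
\[
\autocorr(X)\ =\ (d-2)^2\ =\ (\irr(X)-1)^2,
\]
and the minimal correspondences are those residual to $\Delta$ in the fiber square of a rational covering $X\dra\PP^n$ of degree $d-1$. They all come from projections from points of $X$ if and only if $d\ge 2n$.
\end{theoremalpha}

As in \cite{LM2}, one can say more about correspondences whose degrees are near the minimum.

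\begin{theoremalpha}\label{B}
Let $X$ be as in Theorem~\ref{A}, and let $Z\ne\Delta$ be a self-correspondence with $\deg(a),\deg(b)\le 3d/2$. Then one of the following holds.
\begin{enumerate}
\item $Z$ acts on $H^{n,0}(X)$ by $-1$, and it is residual to $\Delta$ in the fiber square of a rational covering $X\dra\PP^n$ of degree $d-1$ or $d$.
\item $Z$ acts on $H^{n,0}(X)$ by $0$, and $\deg(a),\deg(b)\in\{d-1,d\}$.
\end{enumerate}
\end{theoremalpha}

Both results are deduced from a structure theorem in which only one of the degrees is restricted.

\begin{theoremalpha}\label{C}
For every integer $B\ge1$ there are constants $M$ and $d_1$ with the following property. Let $X\subseteq\PP^{n+1}$ be a very general hypersurface of dimension $n\ge 3$ and degree $d\ge\max\{n+3,d_1\}$, and let $Z\neq\Delta$ be a self-correspondence with $\deg(b)\le Bd$. Then there is a family of reduced curves $R_y\subseteq\PP^{n+1}$ of some degree $q\le B$, defined for general $y\in X$ and having no component in $X$, such that
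\[
X\cdot R_y\ =\ b^{-1}(y)+E_y ,
\]
where $E_y$ is effective, has degree at most $M\sqrt d$, and is supported at no more than $M$ points. In particular $qd-M\sqrt d\le\deg(b)\le qd$.
\end{theoremalpha}

The equality $\irr(X)=d-1$ was proved for $d\ge 2n+1$ by Bastianelli, De Poi, Ein, Lazarsfeld and Ullery \cite{BDELU}, following \cite{BCD}; we establish it in our range along the way. Lower bounds for $\irr(X)$ in smaller degrees are given in \cite{CS,Fi}. Huang, Kadets and Martin \cite{HKM} prove a statement similar to Theorem~\ref{C} for cycles of degree $qd$ on the universal hypersurface, when $d\ge 4qn+3q^3-q^2+1$. The auto-correspondence degree of symmetric squares of curves is studied in \cite{IMZ}.

The proofs in \cite{BCD,BDELU,LM2} rest on the Cayley--Bacharach condition with respect to $K_X$, which says little when $K_X=\OO_X(1)$. We instead view the generic fiber of $b$ as a closed point over the function field of $X$, and consider the conditions that it imposes on first order deformations of $X$. These form a sheaf, whose degree we bound above in terms of the ramification of $b$ (Section~\ref{vary}) and below in terms of the height of the point (Section~\ref{small}). The comparison shows that $b$ is highly ramified, and this forces its fibers onto curves of bounded degree. The idea of drawing positivity from the variation of the equation is due to Clemens, Ein and Voisin \cite{Ein,Voisin}, and our use of Harder--Narasimhan filtrations is in the spirit of Xiao \cite{Xiao}.

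We have not computed $d_0$, and the method does not apply when $d\le n+2$. Since \cite{LM2} covers all $d\ge 2n+2$, only finitely many pairs $(n,d)$ of general type are left undecided.

\begin{question}
Does the formula $\autocorr(X)=(d-2)^2$ hold for these remaining pairs? Does it hold for $d=n+2$?
\end{question}

All varieties are complex unless another ground field is indicated.

\section{Preliminaries}

Write $\PP=\PP^{n+1}$, and let $S=\bigoplus S_t$ be the homogeneous coordinate ring of the projective space under discussion. Fix $X=\{F=0\}\subseteq\PP$ with
\[
n\ge3,\qquad k\ =\ d-n-2\ \ge\ 1 .
\]
We use the generality of $X$ in two ways. First, the coefficients of $F$ are algebraically independent over $\QQ$. Second, the only endomorphisms of the Hodge structure $H^n_{\rm pr}(X,\QQ)$ are the scalars \cite{LM2}. Hence this Hodge structure is simple, and a self-correspondence and its transpose act on $H^{n,0}(X)=S_k$ by the same scalar.

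\subsection*{Slopes and heights}
Let $H$ generate $\Pic(X)$, and put $K=\CC(X)$. We discard closed subsets of $X$ of codimension two whenever convenient. The degree of a coherent sheaf, possibly with torsion, is defined by $c_1(\cF)=(\deg\cF)H$. For $\cF$ torsion-free, $\cF^{\ge\lambda}$ is the part of the Harder--Narasimhan filtration with slopes $\ge\lambda$, and
\[
\deg^+\cF\ =\ \max_{\cF'\subseteq\cF}\deg\cF'\ =\ \int_0^\infty\rk\cF^{\ge\lambda}\,d\lambda .
\]
The function $\deg^+$ is subadditive in exact sequences. Recall that $\mu_{\min}$ and $\mu_{\max}$ are additive in tensor products, and that semistability is preserved by finite pullback and by restriction to general complete intersection curves of large degree \cite{HL}. A quotient $\cF''$ of $\cF$ has degree at least $\mu_{\min}(\cF)\rk\cF''$. If $\cF$ is generically generated by sections, then its quotients have degree $\ge0$, so its subsheaves have degree $\le\deg\cF$.

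We also write $S_t$ for $S_t\otimes\OO_X$, and we identify a $K$-subspace of $S_t\otimes K$ with the saturated subsheaf that it spans. An example is the degree $t$ part $I_Y(t)$ of the ideal of an integral subvariety $Y\subseteq\PP^e_K$. If $\dim Y=j$ and $\overline Y\subseteq\PP^e\times X$ is the closure, the \emph{height} of $Y$ is the integer $\hgt(Y)\ge 0$ such that $\xi^{j+1}\cap[\overline Y]$ pushes forward to $\hgt(Y)H$; here $\xi$ is the hyperplane class. Sections by general constant hyperplanes preserve degree and height. By Bertini they are integral if $j\geq 1$ and $\overline Y$ has image of dimension $\ge2$ in $\PP^e$.

Let $\Gamma\in\PP^e_K$ be a closed point. Denote by $b\colon \widetilde Z\to X$ the normalization of $X$ in the residue field of $\Gamma$, and by $a$ the rational map from $\widetilde Z$ to $\PP^e$. Put $\cB_t=b_*a^*\OO(t)$. We attach five integers to $\Gamma$:
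\begin{itemize}
\item its degree $m$ and its height $h$;
\item the degree $\beta$ of the discriminant divisor $b_*\Ram(b)$;
\item the dimension $s$ of the space of linear forms restricted to $\Gamma$;
\item the least degree $\tau$ in which $\Gamma$ imposes independent conditions on forms.
\end{itemize}

We will twice use Kneser's theorem for fields \cite{HLX}. It states that if $U,V$ are non-zero finite-dimensional $K$-subspaces of an extension field of $K$, and $L'$ is the subfield stabilizing the span $UV$ of their products, then
\begin{equation}\label{kneser}
\dim UV\ \ge\ \dim U+\dim V-[L':K].
\end{equation}

\begin{lemma}\label{point}
Let $\Gamma\in\PP^e_K$ be a closed point.
\begin{enumerate}
\item $\deg\cB_t=th-\beta/2$, and the slopes of $\cB_t$ lie between $(th-\beta)/m$ and $th/m$.
\item $\beta\le2\tau h$ and $\tau\le 2m/s$.
\item $\deg^+\cB_1\le h-\frac14\min\{h,\beta\}$.
\item If $\cL\subseteq\cB_t$ has rank $m$, then $S_1\cL\subseteq\cB_{t+1}$ has degree at least $\deg\cL+h$.
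\end{enumerate}
\end{lemma}

\begin{proof}
(i) The degree is standard. A semistable subsheaf of $\cB_t$ pulls back to a semistable sheaf mapping non-trivially to $a^*\OO(t)$, which gives the upper bound. The lower bound follows in the same way from $\cB_t^*=b_*(a^*\OO(-t)(\Ram(b)))$.

(ii) Since $\cB_\tau$ is generically generated, its degree is non-negative. Let $L$ be the residue field and $V\subseteq L$ the span of $1$ and the affine coordinates, so that $\dim V=s$. If $V^{j+1}\ne L$, its stabilizer $L'$ does not contain $V$, and so $\dim L'V\ge2[L':K]$. Applying \eqref{kneser} to $V^j$ and $L'V$ gives $\dim V^{j+1}\ge\dim V^j+s/2$. The bound on $\tau$ follows.

(iii) A subsheaf of rank $r\le 3m/4$ has degree at most $3h/4$. If $r\ge3m/4$, it has degree at most $h-\beta/2-(m-r)(h-\beta)/m\le h-\beta/4$.

(iv) Over any codimension one point of $X$, a general linear form is invertible on $\widetilde Z$. So the colength of $S_1\cL$ in $\cB_{t+1}$ is at most that of $\cL$ in $\cB_t$.
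\end{proof}

\subsection*{The point defined by a correspondence}
The generic fiber of the second projection of a self-correspondence $Z$ is a closed point $\Gamma\in X_K\subseteq\PP_K$ of degree $m=\deg(b)$. In the next two lemmas $\Gamma$ arises in this way from some $Z\ne\Delta$.

\begin{lemma}\label{corr}
One has
\[
m>\tau\ge k,\qquad h\ge m^{2/3},\qquad \beta\ge h-m,\qquad \beta\ge\min\Big\{m-1,\Big\lfloor\frac{n-1}2\Big\rfloor\Big\}.
\]
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_m$ be the fiber over a general point $y$. As $Z$ acts on $H^{n,0}(X)$ by a scalar $c$, there are $\lambda_i\neq0$ with $\sum\lambda_iQ(x_i)=cQ(y)$ for all $Q\in S_k$. Taking $Q$ divisible by a general linear form through $y$, we see that the $x_i$ are dependent in degree $k-1$. Thus $\tau\ge k$, and of course $\tau<m$.

The Khovanskii--Teissier inequalities for $a^*H$ and $b^*H$ give $h^n\ge m^{n-1}\deg(a)$, whence $h\ge m^{2/3}$. The formula $ka^*H+\Ram(a)\sim kb^*H+\Ram(b)$ gives $\beta\ge k(h-m)$, and so $\beta\ge h-m$.

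For the last inequality we follow Gaffney and Lazarsfeld \cite{GL}. Let $Z_\ell\subseteq\widetilde Z$ be the closed set where $b$ has local degree $>\ell$. Suppose that $\ell<m$, and let $T\subseteq Z_{\ell-1}$ be an irreducible surface. If $T$ missed $Z_\ell$, the local degree would be constant along $T$, and the diagonal would be a proper open and closed subset of $\widetilde Z\times_XT$. But this fiber product is the preimage of the diagonal under a finite map $\widetilde Z\times T\to\PP\times\PP$, so it is connected by the Fulton--Hansen theorem \cite[\S3.3]{PAG}. Hence $Z_\ell$ meets every surface in $Z_{\ell-1}$, and by induction $\dim Z_\ell\ge n-2\ell$ as long as $2\ell\le n$.

So $Z_\ell$ contains a curve when $\ell=\min\{m-1,\lfloor (n-1)/2\rfloor\}$. The discriminant has multiplicity at least $\ell$ at the image of any $z\in Z_\ell$. Indeed, the local fundamental group of its complement is generated by loops in a general small disc passing near $b(z)$. As $\widetilde Z$ is normal, the part of $\widetilde Z$ near $z$ therefore induces a connected covering of this disc, of degree $>\ell$, and Riemann--Hurwitz applies. Finally, Pukhlikov \cite[Proposition 5]{Puk} proved that a divisor in $|\beta H|$ on a smooth hypersurface of dimension $\ge3$ has multiplicity at most $\beta$ along any curve. Thus $\beta\ge\ell$.
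\end{proof}

\begin{lemma}\label{span}
Let $Y\subseteq\PP_K$ be an integral subvariety containing $\Gamma$. If $Y$ is a surface, then $s\le3\deg Y$. If $Y$ is a curve contained in $X_K$, then $s\le 60\deg Y/d$.
\end{lemma}

\begin{proof}
An irreducible surface of degree $\delta$ spans at most a $\PP^{\delta+1}$, which gives the first statement. For the second, let $R\subseteq X$ be a component of a general fiber of $\overline Y\to X$, with degree $q$ and geometric genus $g$, spanning a $\PP^r$. It suffices to show that $r+1\le60q/d$.

Since $R$ moves in a family covering $X$, the divisor $K_{\widetilde R}-H$ on its normalization is effective \cite[\S1]{BDELU}. Hence $g\ge 2$ and $r\ge2$, and Clifford's theorem gives $h^0(\widetilde R,H)\le q/2+1$ and $q\ge4$. A general hyperplane section of $R$ is in linearly general position, so it imposes independent conditions in some degree $\tau_0\le2q/r$. By Castelnuovo's argument, $g\le\tau_0q$, and $R$ imposes at least $(d-\tau_0)q$ conditions on forms of degree $d$.

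Now $R\subseteq\PP$ is defined over a field of transcendence degree at most $4g+(n+2)h^0(\widetilde R,H)$. As $F$ vanishes on $R$ and has algebraically independent coefficients, we get
\[
(d-\tau_0)q\ \le\ 4\tau_0q+\tfrac34\,qd .
\]
Thus $\tau_0\ge d/20$, so $r\le40q/d$, and $r+1\le 3r/2\le 60q/d$.
\end{proof}

\section{Varying the equation}\label{vary}

It is convenient to express deformations of $X$ by derivations of the field $\CC$. For each coefficient of $F$, choose a derivation of $\CC$ that takes the value $1$ on it and kills the other coefficients. Let $\cT$ be the sheaf of derivations of $\OO_X$ whose restriction to $\CC$ is an $\OO_X$-linear combination of the chosen ones. Its local sections act on $S\otimes\OO_X$ through the coefficients. Since $X$ is smooth, the map $\partial\mapsto\partial F$ gives an exact sequence
\[
0\longrightarrow T_X\longrightarrow\cT\longrightarrow S_d\longrightarrow0,
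\]
and in particular $\deg\cT=-k$.

Say that $\partial$ \emph{fixes} an integral subvariety $Y\subseteq\PP_K$ if $\partial I_Y\subseteq I_Y$. Such derivations form a saturated subsheaf $\cT_Y\subseteq\cT$, and we put $\cN_Y=\cT/\cT_Y$. A derivation fixes a closed point if and only if its extension to the residue field kills the affine coordinates. Recall also that a derivation preserving an ideal preserves the minimal primes of that ideal.

Suppose that $\Gamma$ comes from a self-correspondence and that $\cT'\subseteq\cT_\Gamma$. Then $\partial F\in I_\Gamma(d)$ for $\partial\in\cT'$. Moreover $\cT_\Gamma\cap T_X=0$, because $a$ is generically finite. Hence $\cT'$ embeds in $I_\Gamma(d)$, and $N=S_d/\cT'$ satisfies
\begin{equation}\label{N}
\deg N\ =\ \deg(\cT/\cT')+k,\qquad \rk N\ \le\ \rk(\cT/\cT').
\end{equation}
The next two lemmas bound the right-hand sides.

\begin{lemma}\label{cost}
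For any closed point $\Gamma\in\PP_K$:
\begin{enumerate}
\item $\rk\cN_\Gamma\le m(n+1)$ and $\deg^+\cN_\Gamma\le(n+2)\deg^+\cB_1+2\beta$;
\item $\rk\cN_\Gamma\le s(n+2+m)$ and $\deg^+\cN_\Gamma\le(n+2+m)\,sh/m+2\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The derivations preserving the ideal of the reduced branch divisor of $b$ form a subsheaf $\cT_{\log}\subseteq\cT$ with torsion quotient of degree at most $\beta$. They lift to $\widetilde Z$. Applying them to the coordinates of $\Gamma$, we get a map
\[
\cT_{\log}\ \longrightarrow\ b_*a^*T_\PP\ =\ (S_1^*\otimes\cB_1)/\cB_0
\]
with kernel $\cT_{\log}\cap\cT_\Gamma$. As $\deg\cB_0=-\beta/2$, this proves (i).

For (ii), put $\cA=I_\Gamma(1)$ and $\cE=S_1/\cA\subseteq\cB_1$. Then $\cE$ has rank $s$ and degree at most $sh/m$. Differentiating linear forms defines a map $\cT\to\cA^*\otimes\cE$. The target is generically generated, of rank at most $s(n+2)$ and degree $(n+2)\deg\cE$. A section of $\cT_{\log}$ in the kernel moves $\Gamma$ inside its linear span, so it is sent to $(\cE^*\otimes\cB_1)/\cB_0$. Since $\mu_{\max}(\cE^*)\le0$, we have $\deg^+(\cE^*\otimes\cB_1)\le sh$. Adding these contributions gives (ii).
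\end{proof}

\begin{lemma}\label{costcurve}
Let $\Gamma$ come from a self-correspondence, and let $R\subseteq\PP_K$ be an integral curve through $\Gamma$, of degree $q$ and height $\eta$. Suppose that a general hyperplane section of $R$ imposes independent conditions in degree $\tau'$, and put $\nu=2\tau'+3$. Then
\[
\rk\cN_R\le\nu q(n+1),\qquad\deg^+\cN_R\le\nu(n+2+4\tau')\eta .
\]
Moreover $\cT_R/(\cT_R\cap\cT_\Gamma)$ has rank at most $m$ and degree at most $2h+\beta$.
\end{lemma}

\begin{proof}
Choose general coordinates defined over $\QQ$, and put $u=x_1/x_0$. Let $\Xi_1,\dots,\Xi_\nu$ be the fibers of $u\colon R\to\PP^1_K$ over general rational numbers. They are closed points of degree $q$ and height $\eta$. By Lemmas~\ref{point} and~\ref{cost}(i), the first assertion will follow once we show that any $\partial$ fixing all the $\Xi_i$ fixes $R$.

Extend $\partial$ to $K(R)$ so that $\partial u=0$. The poles of $\partial(x_j/x_0)$ on the normalization of $R$ are bounded by the fiber over $u=\infty$ plus the ramification divisor of $u$. A geometric component of degree $q'$ has genus $g'\le\tau'q'$, so there are at most $3q'+2g'-2<\nu q'$ poles on it. But $\partial(x_j/x_0)$ vanishes on every $\Xi_i$. So it is zero for all $j$, and $\partial$ fixes $R$.

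Finally, $\partial\mapsto\partial(u|_\Gamma)$ defines a map $\cT_{\log}\to\cB_2$, and $\deg^+\cB_2\le2h$. A derivation in its kernel kills the minimal polynomial of $u|_\Gamma$. If it also fixes $R$, then it fixes $\Gamma$.
\end{proof}

\section{Forms of small height}\label{small}

We now look for lower bounds on the degree of the sheaf $N$ in \eqref{N}. For $Y\subseteq\PP^e_K$ integral and $\sigma>0$, define
\[
\phi_Y(\sigma,t)\ =\ \min\big\{\deg N+\sigma\rk N\ :\ N=S_t/\cK,\ \ \cK\subseteq I_Y(t)\big\}.
\]
The minimum is attained when $\cK$ is $J_Y(\sigma,t)=I_Y(t)^{\ge-\sigma}$, and
\[
\phi_Y(\sigma,t)\ =\ \int_0^\sigma\rk\big(S_t/J_Y(\lambda,t)\big)\,d\lambda .
\]
For fixed $\lambda$ the $J_Y(\lambda,t)$ form a homogeneous ideal. For any homogeneous ideal, the ratio of the Hilbert function of the quotient to $\dim S_t$ is non-increasing, as one sees by passing to an initial ideal. Therefore
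\begin{equation}\label{density}
\phi_Y(\sigma,t)/\dim S_t\ \text{ is non-increasing in }t .
\end{equation}
If $Y'=Y\cap\{\ell=0\}$ is an integral constant hyperplane section, then filtering $N$ by the image of $\ell S_{t-1}$ gives
\begin{equation}\label{slice}
\phi_Y(\sigma,t)\ \ge\ \phi_Y(\sigma,t-1)+\phi_{Y'}(\sigma,t).
\end{equation}
For a closed point, the choice $\cK=I_\Gamma(t)$ gives
\begin{equation}\label{trivial}
\phi_\Gamma(\sigma,t)\ \le\ th+\sigma m .
\end{equation}
We will show that \eqref{trivial} is nearly sharp unless $\Gamma$ lies on a curve or surface of small degree and height.

Say that a non-zero ideal sheaf on $\PP^e_K$ has \emph{type} $(\sigma,t)$ if it is generated by a subspace $J\subseteq S_t\otimes K$ with $\mu_{\min}(J)\ge-\sigma$. The following is an instance of Viehweg's fiber product trick \cite{Vie}. We refer to \cite[Chapter 9]{PAG} for multiplier ideals.

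\begin{lemma}\label{nadel}
Let $\fb$ and $\fa$ have types $(\sigma,t)$ and $(\sigma',t')$. Let $c,c'\ge0$ be rational, and put $\cJ=\cJ(\fb^c\fa^{c'})$. If $r\ge ct+c't'$, then $\cJ(r)$ is globally generated, $H^1(\cJ(r))=0$, and the space $G=H^0(\cJ(r))\subseteq S_r\otimes K$ satisfies
\[
\mu_{\min}(G)\ \ge\ -(c\sigma+c'\sigma').
\]
\end{lemma}

\begin{proof}
The first two statements follow from Nadel vanishing and Castelnuovo--Mumford regularity. For the third, restrict to a general complete intersection curve $C\subseteq X$ of large degree. On $C\times(\PP^e)^i$, let $\fb_i$ and $\fa_i$ be the products of the pullbacks of $\fb$ and $\fa$ from the $i$ factors, and put $\cJ_i=\cJ(\fb_i^c\fa_i^{c'})$. Let $\xi$ be the sum of the $i$ hyperplane classes.

The ideal $\fb_i$ is generated by $J^{\otimes i}$. So on a log resolution the class $t\xi+i\sigma H$ minus the divisor of $\fb_i$ is nef, and similarly for $\fa_i$. Take a divisor $D$ on $C$ of the least degree exceeding $i(c\sigma+c'\sigma')(H\cdot C)$. Kawamata--Viehweg vanishing gives
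\[
H^1\big(\cJ_i(r\xi+K_C+D)\big)=0 .
\]
Fix $p_0\in C$. For general $p\in C$ we may apply this with $D+p_0-p$ in place of $D$, and so the sections of $\cJ_i(r\xi+K_C+D+p_0)$ surject onto those of its restriction to the fiber over $p$. By generic restriction and the product formula for multiplier ideals, the latter space is $G_p^{\otimes i}$. Thus $(G|_C)^{\otimes i}(K_C+D+p_0)$ is generically generated. Now let $i\to\infty$.
\end{proof}

\begin{lemma}\label{component}
Let $e\le3$, let $\fb$ have type $(\sigma,t)$ on $\PP^e_K$, and let $Y$ be an irreducible component of its zero locus, of dimension $j$.
\begin{enumerate}
\item $J_Y(3\sigma,3t)$ generates the ideal of $Y$ at the generic point of $Y$.
\item If $j=0$, then $\tau(Y)\le4t$, and $\phi_Y(4\sigma,r)\ge(r-4t)\hgt(Y)$ for all $r$.
\item If $\overline Y$ dominates $\PP^e$, then $\phi_Y(9\sigma,9t)\ge t^j\big(t\hgt(Y)+\sigma\deg(Y)\big)$.
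\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $c\le3$ be the log canonical threshold of $\fb$ at the generic point of $Y$. There $\cJ(\fb^c)$ coincides with the ideal of $Y$, and Lemma~\ref{nadel} applies with $r=3t$.

(ii) We use the usual tie-breaking argument. Let $\fa$ be the ideal of $Y$, of some type $(\sigma',t')$. Choose a rational number $0<c'<1$ with $c't'\le t$ and $c'\sigma'\le\sigma$. Let $c\le 3$ be the least number such that $\cJ_2=\cJ(\fb^c\fa^{c'})$ is non-trivial at $Y$. Since $Y$ is an isolated zero of $\fb$, the ideal $\cJ_1=\cJ(\fb^c)$ is trivial at $Y$, and $\cJ_2=\cJ_1\cap\fa$. For $r\ge4t$, Lemma~\ref{nadel} shows that the spaces $G_i(r)=H^0(\cJ_i(r))$ have $\mu_{\min}\ge-4\sigma$, and that $\cL_r=G_1(r)/G_2(r)$ has full rank in the sheaf $\cB_r$ attached to $Y$. Hence $\tau(Y)\le4t$. Since $S_1\cL_r\subseteq\cL_{r+1}$, Lemma~\ref{point}(iv) gives
\[
\deg\cL_r\ \ge\ (r-4t)\hgt(Y)-4\sigma\deg(Y).
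\]
Now let $N=S_r/\cK$ with $\cK\subseteq I_Y(r)$, and let $N_i\subseteq N$ be the image of $G_i(r)$. Then $N_1/N_2=\cL_r$, so
\[
\deg N\ \ge\ \deg N_1\ \ge\ \deg\cL_r-4\sigma\rk N_2\ \ge\ (r-4t)\hgt(Y)-4\sigma\rk N .
\]

(iii) When $j=0$ we have $\rk N\ge\deg(Y)$ in the last display. Thus $\phi_Y(5\sigma,r)\ge t\hgt(Y)+\sigma\deg(Y)$ for $r\ge5t$. The hypotheses pass to a general hyperplane section of $Y$. By induction on $j$, summing \eqref{slice} over $t$ consecutive degrees, we find that $\phi_Y(5\sigma,r)\ge t^j(t\hgt(Y)+\sigma\deg(Y))$ for $r\ge(5+j)t$.
\end{proof}

To get estimates independent of $n$, we project to $\PP^3$ and then lift the subvarieties found there. The lifting is done by differentiating with respect to the projection, much as in the lifting problem for hyperplane sections \cite{CC}. Put $A=4\cdot9^3$.

\begin{proposition}\label{dichotomy}
Let $\Gamma$ come from a self-correspondence. Let $t\ge1$ be an integer and $\sigma>0$ a real number, with $m\sigma\le th$ and $\sigma t^2>18h$. Then one of the following holds.
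\begin{enumerate}
\item $\tau\le At$, and
\[
\phi_\Gamma(A\sigma,r)\ge(r-At)h\ \text{ for all }r,\qquad \phi_\Gamma(A\sigma,r)\ge\frac{r^3h}{8A^2t^2}\ \text{ for }r\le2At .
\]
\item $\Gamma$ lies on an integral subvariety $Y\subseteq\PP_K$ of dimension $j\in\{1,2\}$ with
\[
\deg(Y)\le\frac{18h}{\sigma t^{j-1}},\qquad\hgt(Y)\le\frac{18h}{t^j}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $k_0\subseteq\CC$ be a countable algebraically closed field over which $X$ and the correspondence are defined. Write $z_\alpha=x_\alpha$ for $4\le \alpha\le n+1$, and put
\[
u_i=x_i+\sum_\alpha c_{i\alpha}z_\alpha\qquad(0\le i\le3),
\]
where the $c_{i\alpha}\in\CC$ are algebraically independent over $k_0$. Let $\pi$ be the projection to $\PP^3$ given by the $u_i$. The point $\Gamma'=\pi(\Gamma)$ has degree $m$ and height $h$. For a quotient $N$ of $S_r$, the image in $N$ of the forms in the $u_i$ has no larger degree or rank, so $\phi_{\Gamma'}\le\phi_\Gamma$.

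The zero loci of $J_{\Gamma'}(9^l\sigma,9^lt)$ decrease with $l$. Comparing their dimensions at $\Gamma'$, we find $0\le l\le3$ such that the loci with indices $l$ and $l+1$ share a component $Y'\ni\Gamma'$. Put $(\sigma_1,t_1)=(9^l\sigma,9^lt)$ and $j=\dim Y'$. Then
\begin{equation}\label{persist}
J_{\Gamma'}(9\sigma_1,9t_1)\ \subseteq\ I_{Y'} .
\end{equation}
If $j=0$, then Lemma~\ref{component}(ii) gives the first two statements of (i) for $\Gamma'$. The third follows by applying \eqref{density} between the degrees $r$ and $2At$. So (i) holds for $\Gamma$.

Assume that $j\ge1$. As $n\ge3$, the closure of $Y'$ dominates $\PP^3$. By Lemma~\ref{component}(iii), which is obvious when $Y'=\PP^3_K$, and by \eqref{persist} and \eqref{trivial},
\[
t_1^j\big(t_1\hgt(Y')+\sigma_1\deg(Y')\big)\ \le\ \phi_{Y'}(9\sigma_1,9t_1)\ \le\ \phi_{\Gamma'}(9\sigma_1,9t_1)\ \le\ 18t_1h .
\]
Since $\sigma t^2>18h$, this excludes $j=3$. It also shows that $Y'$ satisfies the bounds in (ii). It remains to lift $Y'$ to $\PP_K$.

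Let $J_\nu$ be the part with slopes $\ge-3\sigma_1$ of the space of forms in $I_\Gamma(3t_1)$ that have degree at most $\nu$ in $z$, when written in the coordinates $(u,z)$. Thus $J_0\subseteq J_1\subseteq J_2$. By Lemma~\ref{component}(i) and \eqref{persist}, $J_0$ generates the ideal of $Y'$ at its generic point. A $k_0$-derivation $\partial$ of $\CC$ acts on $\OO_X$ and on $S\otimes\OO_X$. It preserves $I_\Gamma$ and raises the degree in $z$ by at most one. By the Leibniz rule, $(J_\nu+\partial J_\nu)/J_\nu$ is a quotient of $J_\nu$. Therefore
\begin{equation}\label{raise}
\partial J_\nu\ \subseteq\ J_{\nu+1}.
\end{equation}

Choose $i$ and $P_0\in J_0$ with $\partial P_0/\partial u_i\notin I_{Y'}$. Let $\partial_\alpha$ be a $k_0$-derivation that sends $c_{i\alpha}$ to $1$ and kills the other coefficients of $\pi$. For $P\in J_0$ we have
\[
\partial_\alpha P\ =\ Q_\alpha+z_\alpha Q,\qquad Q=\partial P/\partial u_i,
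\]
where $Q_\alpha$ is a form in $u$ alone. Taking $P=P_0$, the equations $z_\alpha=-Q_\alpha/Q$ define a subvariety $Y\subseteq\PP_K$ that maps birationally onto $Y'$.

\begin{claim}
The forms in $J_2$ vanish on $Y$.
\end{claim}

Let $\widetilde J$ be the sheaf generated by the tuples $(Q,(Q_\alpha))$ coming from local sections $P$ of $J_0$, together with $0\oplus J_0^{\oplus(n-2)}$. It is an extension of a quotient of $J_0$ by $J_0^{\oplus(n-2)}$, so $\mu_{\min}(\widetilde J)\ge-3\sigma_1$. Every tuple in $\widetilde J$ satisfies $Q_\alpha+z_\alpha Q\in I_\Gamma$. For $U\in J_2$, the form $Q^2\,U(u,-Q_\alpha/Q)$ is linear in $U$ and quadratic in the tuple. It therefore defines a map
\[
J_2\otimes\Sym^2\widetilde J\ \longrightarrow\ I_{\Gamma'}(9t_1-2).
\]
The image has $\mu_{\min}\ge-9\sigma_1$, so it lies in $I_{Y'}$ by \eqref{persist}. This proves the claim.

It follows that $J_1$ generates the ideal of $Y$ at its generic point. By \eqref{raise} and the claim, $I_Y$ is then stable under all $k_0$-derivations of $\CC$. Hence $Y$ is defined over $k_0(X)$, and the projection $\pi$ is generic with respect to $Y$ and $\Gamma$. Its center has codimension $4$, so it misses their join, which has dimension at most $3$. Since $\pi(\Gamma)\in\pi(Y)$, we conclude that $\Gamma\in Y$. The center also misses the part of $\overline Y$ lying over a general curve in $X$, so $Y$ and $Y'$ have the same degree and height.
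\end{proof}

\section{Proof of Theorem~\ref{C}}

Fix $B$, and let $\Gamma$ come from a self-correspondence $Z\ne\Delta$ with $m\le Bd$. Throughout this section $d$ is large in terms of $B$, and the constants in $O(\cdot)$ and $o(\cdot)$ depend only on $B$. By Lemma~\ref{corr}, $k\le m\le m^{1/3}h=o(dh)$.

\begin{lemma}\label{lower}
There is an absolute constant $\gamma>0$ such that every quotient $N=S_d/\cK$ with $\cK\subseteq I_\Gamma(d)$ and $\rk N\le sd^{3/2}$ has $\deg N\ge\gamma dh$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{dichotomy} with $t=19d$ and $\sigma=h/(sd^{2/3})$; its hypotheses hold because $s\le n+2<d$. A surface as in (ii) would have degree less than $s/3$, contrary to Lemma~\ref{span}. A curve as in (ii) would have height less than $h/d$. It would then lie in $X_K$, since otherwise its intersection with $X_K$ would have height less than $h$. Its degree is at most $18sd^{2/3}$, which again contradicts Lemma~\ref{span}. So (i) holds, and
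\[
\deg N\ \ge\ \phi_\Gamma(A\sigma,d)-A\sigma\rk N\ \ge\ \frac{dh}{8(19A)^2}-Ad^{5/6}h.\qedhere
\]
\end{proof}

\begin{proposition}\label{ramified}
One has $\beta\ge\gamma dh/4$.
\end{proposition}

\begin{proof}
Put $\epsilon=\gamma/(4B+4)$ and $N=S_d/\cT_\Gamma$. Suppose first that $s\le\epsilon m$. By \eqref{N} and Lemma~\ref{cost}(ii), $N$ has rank $O(sd)$, and Lemma~\ref{lower} gives
\[
\gamma dh\ \le\ \deg N\ \le\ (B+1)\epsilon\,dh+2\beta+k .
\]
The assertion follows.

We now show that the case $s>\epsilon m$ does not occur. In this case Lemmas~\ref{point}(ii) and~\ref{corr} give $k\le\tau=O(1)$ and $\beta=O(h)$. In particular $n=d-O(1)$. As $m\ge2$, Lemma~\ref{corr} gives $\beta\ge m/(3B)$, and then $h\le\beta+m\le4B\beta$. By \eqref{N} and Lemmas~\ref{cost}(i) and~\ref{point}(iii),
\begin{equation}\label{upper}
\rk N\le md,\qquad\deg N\ \le\ \Big(1-\frac1{16B}\Big)dh+O(h).
\end{equation}
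Apply Proposition~\ref{dichotomy} with $t=\lceil d^{2/3}\rceil$ and $\sigma=h/(32ABm)$. Alternative (i) gives
\[
\deg N\ \ge\ (d-At)h-A\sigma md\ =\ \Big(1-\frac1{32B}-o(1)\Big)dh,
\]
which contradicts \eqref{upper}. A surface as in (ii) would have degree $O(m/t)=o(s)$, contrary to Lemma~\ref{span}.

So $\Gamma$ lies on a curve $R$ of degree $q=O(m)=O(s)$ and height $\eta=o(h)$. Two general hyperplane sections of $R$ span the same linear space as $R$. Hence the invariant $s$ of either of them is at least half that of $\Gamma$. By Lemma~\ref{point}(ii), we may take $\tau'\le 4q/s=O(1)$ in Lemma~\ref{costcurve}. That lemma and \eqref{N} show that $S_d/(\cT_R\cap\cT_\Gamma)$ has rank $O(sd)$ and degree $O(d\eta+h)=o(dh)$. This contradicts Lemma~\ref{lower}.
\end{proof}

By Lemma~\ref{point}(ii) we now have $m>\tau\ge\gamma d/8$. Apply Proposition~\ref{dichotomy} once more, with $t=\lfloor\gamma d/(9A)\rfloor$ and $\sigma=th/m$. Alternative (i) is excluded by the bound on $\tau$, and a surface in (ii) would have degree less than $1$. Therefore
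\[
\Gamma\text{ lies on an integral curve }R\subseteq\PP_K\text{ of degree }q=O(1).
\]
By Lemma~\ref{span}, $R\not\subseteq X_K$. So $\eta=\hgt(R)\ge h/d>0$, and thus $\eta\ge1$.

Reduced curves of bounded degree span linear spaces of bounded dimension, and so form a bounded family. Hence the regularity of $I_R$, the arithmetic genus of $R$ and its number of singular points are all $O(1)$. In particular $\Gamma$ is a smooth point of $R$. It remains to bound the rest of $X_K\cap R$.

Over the codimension one points of $X$ we may resolve $\overline R$ by alternately normalizing and blowing up the singular locus. Call the result $\rho\colon\cS\to X$. Derivations of $\overline R$ lift to $\cS$, because they lift to the normalization and preserve the singular locus \cite{Sei}. Write
\[
\cV(D)=\rho_*\OO_\cS(D),\qquad\cV_t=\cV(t\xi),\qquad\cE_t=S_t/I_R(t)\subseteq\cV_t .
\]
Let $D_1\subseteq\cS$ be the prime divisor over $\Gamma$, and write $\operatorname{div}_{\cS}(F)=D_1+D_2$.

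\medskip\noindent\emph{Step 1: the degrees of $\cV_t$ and $\cE_t$.}
Let $\Xi=R\cap\{\ell=0\}$ be a general hyperplane section. The quotient $\cV_t/\ell\cV_{t-1}$ embeds in the sheaf $\cB_t$ attached to $\Xi$, and $\cV_{-1}=0$. By Lemma~\ref{point}(i),
\begin{equation}\label{Vt}
\mu_{\max}(\cV_t)\le t\eta,\qquad\deg^+\cV_t\le\tbinom{t+1}2\eta .
\end{equation}
For $t$ beyond a bounded value, $\cE_t/\ell\cE_{t-1}$ maps onto $S_t/I_\Xi(t)$ with torsion kernel. The latter sheaf has degree at least $(t-q)\eta$ by Lemma~\ref{point}(iv). Hence
\begin{equation}\label{Et}
\deg\cE_t\ \ge\ t^2\eta/2-O(t\eta).
\end{equation}
Also $I_R$ is generated in a bounded degree $t_0$, so that
\[
\mu_{\min}(I_R(d))\ \ge\ \mu_{\min}(I_R(t_0))\ \ge\ -\deg\cE_{t_0}\ \ge\ -O(\eta).
\]

\medskip\noindent\emph{Step 2: deformations that fix $R$.}
A derivation that fixes $R$ and kills $F$ fixes $\Gamma$. So $\cT_R$ embeds in $S_d$. By Lemma~\ref{costcurve} and the computation in \eqref{N}, the quotient has rank $O(d)$ and degree $O(d\eta)$. The image of $I_R(d)$ in this quotient has degree $\ge-O(d\eta)$. If $\cK$ is the image of $\cT_R$ in $\cE_d$, it follows that $\deg(\cE_d/\cK)\le O(d\eta)$. By \eqref{Vt} and \eqref{Et},
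\[
\deg\cK\ \ge\ d^2\eta/2-O(d\eta)\ \ge\ \deg^+\cV_d-O(d\eta).
\]
Locally on $\cS$ we have $F=f_1f_2$, with $f_i$ an equation of $D_i$. For $\partial\in\cT_R$ the Leibniz rule gives $\partial F\in(f_1,f_2)$. Thus $\cK\subseteq\rho_*\mathcal I(d\xi)$, where $\mathcal I$ is the ideal of $D_1\cap D_2$. We claim that
\begin{equation}\label{split}
\deg^+\cV(D_1)+\deg^+\cV(D_2)\ \ge\ d^2\eta/2-O(d\eta)\ \ge\ \deg^+\cV_d-O(d\eta).
\end{equation}
If $D_1\le D_2$, then $\cK\subseteq\cV(D_2)$ and this is clear. Otherwise the Koszul complex gives an exact sequence
\[
0\to\rho_*\OO_\cS\to\cV(D_1)\oplus\cV(D_2)\to\rho_*\mathcal I(d\xi)\to R^1\rho_*\OO_\cS .
\]
The last sheaf is locally free in codimension one and dual to $\rho_*\omega_{\cS/X}$. So it has $\deg^+=0$, by Fujita's semipositivity theorem \cite{Fuj}. The Stein factorization of $\rho$ is dominated by the covering attached to $\Xi$, so $\deg\rho_*\OO_\cS\ge-\beta(\Xi)/2\ge-q\eta$. This proves \eqref{split}.

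\medskip\noindent\emph{Step 3: one of the two terms in \eqref{split} is small.}
Put $r_i(\lambda)=\rk\cV(D_i)^{\ge\lambda}$ and $\mu_i=\mu_{\max}(\cV(D_i))$, so that $0\le\mu_i\le d\eta$. Multiply sections, and apply \eqref{kneser} in $K(R)$, where stabilizers have degree at most $q$. This gives
\begin{align*}
\rk\cV_d^{\ge\lambda}&\ \ge\ r_1(0)+r_2(\lambda)-q&&(0\le\lambda\le\mu_2),\\
\rk\cV_d^{\ge\mu_2+\lambda}&\ \ge\ r_1(\lambda)&&(\lambda\ge0).
\end{align*}
Integrating, we find that
\[
\deg^+\cV_d\ \ge\ \mu_2\big(r_1(0)-q\big)+\deg^+\cV(D_1)+\deg^+\cV(D_2).
\]
By \eqref{split}, $\mu_2r_1(0)=O(d\eta)$, and symmetrically $\mu_1r_2(0)=O(d\eta)$. Since $\deg^+\cV(D_i)\le\mu_ir_i(0)$, the product of the two terms on the left of \eqref{split} is $O(d^2\eta^2)$. Their sum is at least $d^2\eta/3$, so one of them is $O(\eta)$. Let $D\in\{D_1,D_2\}$ be the corresponding divisor. Then
\[
\deg^+\cV_d-\deg^+\cV(d\xi-D)\ =\ O(d\eta).
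\]

\medskip\noindent\emph{Step 4: conclusion.}
Let $\delta$ be the degree of $D$ on the generic fiber of $\rho$, and let $e(\lambda)$ be the rank of the restriction of $\cV_d^{\ge\lambda}$ to $D$ there. The sheaf $\cV(d\xi-D)^{\ge\lambda}$ lies in the kernel of this restriction, so Step 3 gives
\begin{equation}\label{integral}
\int_0^\infty e(\lambda)\,d\lambda\ =\ O(d\eta).
\end{equation}
By \eqref{Et} there are a bounded integer $t_1$ and a constant $c>0$, depending only on $B$, such that $\cE_{t_1}^{\ge c\eta}$ has a non-zero rational section $P$. For $0\le\nu\le d/t_1$, the space $P^\nu\cE_{d-\nu t_1}$ lies in the generic fiber of $\cV_d^{\ge\nu c\eta}$. It has codimension $O(\nu+1)$ in the generic fiber of $\cV_d$, whose restriction to $D$ has rank $\delta-O(1)$. Thus
\[
e(\nu c\eta)\ \ge\ \delta-O(\nu+1).
\]
Since $\delta\le qd$, we conclude from \eqref{integral} that $\delta=O(\sqrt d)$. As $D_1$ has degree $m\ge\gamma d/8$, it must be that $D=D_2$.

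Finally, suppose that $D_2$ is supported at $j$ geometric points of the generic fiber, and take $\nu=\lfloor d/(2t_1)\rfloor$. All but $O(1)$ of these points are smooth points of $R$ where $P\ne0$. Since $j\le\delta\le d/2$, they impose independent conditions on $P^\nu\cE_{d-\nu t_1}$. So $e(\nu c\eta)\ge j-O(1)$, and \eqref{integral} gives $j=O(1)$. Now $qd=m+\delta\le Bd+O(\sqrt d)$, whence $q\le B$. This completes the proof of Theorem~\ref{C}.\qed

\section{Proof of Theorems~\ref{A} and~\ref{B}}

Let $M$ be the constant of Theorem~\ref{C} for $B=2$, and assume that $d$ is large. Then every self-correspondence $Z\ne\Delta$ has
\begin{equation}\label{rough}
\deg(a),\ \deg(b)\ \ge\ d-M\sqrt d .
\end{equation}
If moreover $\deg(b)\le3d/2$, then the curves $R_y$ are lines.

Consider a family of lines parametrized by a smooth projective $n$-fold $W$. It is given by a rank two quotient $\cE$ of $S_1\otimes\OO_W$, and its \emph{order} is the degree of $\mu\colon\PP(\cE)\to\PP$. Suppose that the general line does not lie in $X$. Since $X$ is not covered by lines, every component of $\mu^*X$ that dominates $X$ also dominates $W$. By the projection formula, the order is the sum of the degrees over $X$ of these components, counted with multiplicity.

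The following divisibility takes the place of the results of Ein and Voisin used in \cite{BDELU,LM2}.

\begin{lemma}\label{divisible}
Let $p_1,p_2\colon W\to X$ be morphisms, possibly equal, such that $X\cdot\ell_w\ge p_1(w)+p_2(w)$ for general $w\in W$. If $p_1$ is not surjective, then the order of the family is divisible by $d-1$.
\end{lemma}

\begin{proof}
Put $u=p_1^*H$, $u'=p_2^*H$ and $v=c_1(\cE)-u$, so that $u$ and $v$ are the Chern roots of $\cE$. Let $\cA$ be the kernel of $S_1\otimes\OO_W\to\cE$, and let $\mathsf h_j$ denote the complete symmetric polynomial of degree $j$. The order is $c_n(\cA^*)=\mathsf h_n(u,v)$.

If $p_1=p_2$, the lines are tangent to $X$ at $p_1$. As $X$ is smooth, $dF$ then gives a surjection $\cA^*\to p_1^*\OO(d-1)$. So $c_n(\cA^*)$ is divisible by $d-1$.

Suppose that $p_1\ne p_2$. The preimage of $\Delta$ under $(p_1,p_2)$ is a divisor $E$ of class $u'-v$, and $u=u'$ on $E$. Let $\Lambda$ be the degree of $(p_1,p_2)^*[\Delta]$. Modulo $d-1$ we have
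\[
c(p_1^*T_X)\ =\ \frac{(1+u)^{n+2}}{1+du}\ \equiv\ (1+u)^{n+1}.
\]
The excess intersection formula \cite[Proposition 6.1]{Ful}, together with the relation $-E|_E=(v-u)|_E$, then gives
\[
\Lambda\ =\ \int_W\frac{c(p_1^*T_X)\,E}{1+E}\ \equiv\ E\cdot\sum_{j=0}^{n-1}\tbinom{n+1}ju^j(v-u)^{n-1-j}\ =\ E\cdot\mathsf h_{n-1}(u,u,v).
\]
The right-hand side equals $(u'-v)\,\mathsf h_{n-1}(u,u',v)=\mathsf h_n(u,u')-\mathsf h_n(u,v)$.

On the other hand, $p_1^*$ kills $H^{n,0}(X)$, so by simplicity it kills $H^n_{\rm pr}(X)$. The K\"unneth decomposition of $[\Delta]$ therefore gives $d\Lambda=\mathsf h_n(u,u')$. Hence $\mathsf h_n(u,v)\equiv(d-1)\Lambda\equiv0$.
\end{proof}

\begin{proposition}\label{irr}
One has $\irr(X)=d-1$. Moreover, the general fiber of any rational covering $X\dra\PP^n$ of degree $d-1$ lies on a line.
\end{proposition}

\begin{proof}
Projection from a point of $X$ shows that $\irr(X)\le d-1$. Let $f\colon X\dra\PP^n$ have degree $\delta\le d-1$; note that $\delta\ge2$. By \eqref{rough}, the fiber square of $f$ has exactly one dominant component other than $\Delta$. By Theorem~\ref{C}, any $\delta-1$ points of a general fiber $f^{-1}(w)$ are collinear. As $\delta\ge4$, the whole fiber lies on a line $\ell_w$, and
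\[
X\cdot\ell_w\ =\ f^{-1}(w)+E_w,
\]
where $E_w$ has degree $d-\delta\le M\sqrt d$ and is supported at no more than $M$ points.

The $E_w$ do not sweep out $X$. Otherwise, pulling back by $f$ would give a self-correspondence with $\deg(b)\le M$. By \eqref{rough} this would be $\Delta$, forcing $E_w\ge f^{-1}(w)$, which is absurd. So the family $\{\ell_w\}$ has order one.

If $d-\delta\ge2$, then after a generically finite base change of degree at most $M^2$ we can choose $p_1,p_2$ with $p_1+p_2\le E_w$. The new family has order between $1$ and $M^2$, contradicting Lemma~\ref{divisible}. Thus $\delta=d-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The general fibers $b^{-1}(y)$ and $a^{-1}(x)$ span lines $\ell_y$ and $\ell'_x$. Write
\[
X\cdot\ell_y\ =\ b^{-1}(y)+\epsilon\, y+E'_y,
\]
with $\epsilon\ge0$ and $y\notin E'_y$. By Theorem~\ref{C} and \eqref{rough}, the $E'_y$ do not sweep out $X$. Hence the family $\{\ell_y\}_{y\in X}$ has order $\deg(a)+\epsilon$. Intersecting $\ell_y$ with a general hyperplane defines a rational covering $X\dra\PP^n$ of this degree. So Proposition~\ref{irr} gives
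\begin{equation}\label{final}
\deg(a)+\epsilon\ \ge\ d-1 .
\end{equation}
The cycle cut on $X\times X$ by the family is the restriction of a class on $\PP\times X$, so it kills $H^{n,0}(X)$. Its components that do not dominate the first factor also kill $H^{n,0}(X)$. Therefore $Z$ acts by $-\epsilon$. The same reasoning applies to the transpose of $Z$, which acts by the same scalar. So $x$ has multiplicity $\epsilon$ in $X\cdot\ell'_x$, and $\deg(b)+\epsilon\ge d-1$. If $\epsilon=0$, we obtain (ii).

Suppose that $\epsilon\ge1$. For general $(x,y)\in Z$, both $\ell_y$ and $\ell'_x$ contain $x$ and $y$, so they coincide. The points of $a^{-1}(x)$ are simple in $X\cdot\ell'_x$, and hence $\epsilon=1$. Let $f\colon X\dra Y$ be the map $y\mapsto\ell_y$ onto its image in the Grassmannian. Its degree divides the order $\deg(a)+1$. It is also at least $\deg(a)$, because $f$ is constant on $a^{-1}(x)$. So $\deg(f)=\deg(a)+1$, and the family of lines parametrized by $Y$ has order one. Intersecting with a hyperplane shows that $Y$ is rational.

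The general fiber of $f$ through $y$ lies on $\ell_y$, and its points sweep out $X$. Hence the dominant components of the fiber square of $f$ are $\Delta$ and $Z$. Finally $d-1\le\deg(f)\le d$ by \eqref{final}. This gives (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $Z\neq\Delta$ satisfy $\deg(a)\deg(b)\le(d-2)^2$. By \eqref{rough}, both degrees are at most $3d/2$. Theorem~\ref{B} then shows that both equal $d-2$, and that $Z$ is residual to $\Delta$ in the fiber square of a covering $f\colon X\dra\PP^n$ of degree $d-1$. Conversely every such covering yields a correspondence with these degrees, and such coverings exist. Together with Proposition~\ref{irr}, this proves everything but the last sentence.

The general fiber of $f$ lies on a line, which meets $X$ in one further point. This point defines a rational map $\PP^n\dra X$. If $d\ge2n$, then $X$ contains no rational curves by Voisin's theorem \cite{Voisin}. So this map is constant, and $f$ is birationally the projection from a point of $X$.

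If $d\le2n-1$, then $X$ contains a line $L$. Choose a general linear space $\Pi\subseteq\PP$ of codimension two. A general point of $X$ lies on a unique line meeting both $L$ and $\Pi$, and this defines a rational covering $X\dra L\times\Pi$ of degree at most $d-1$. By Proposition~\ref{irr} its degree is exactly $d-1$. The lines spanned by its fibers have no common point, so the resulting minimal correspondence does not come from a projection.
\end{proof}

\end{document}
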